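\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{On the slices of products of continued fraction Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 28A80 Secondary: 11J06, 28A78}
\keywords{Slices, arithmetic sums, Gauss--Cantor set, Lagrange spectrum}

\begin{abstract}
Let $K_1$ and $K_2$ be Cantor sets defined by restricting continued fraction expansions to concatenations of finitely many words, and assume that $s=\dim K_1+\dim K_2>1$. We show that for each $\epsilon>0$, and in every direction which is neither horizontal nor vertical, there is an open strip of parallel lines all of which meet $K_1\times K_2$ in dimension at least $s-1-\epsilon$. Moreover, $K_1+K_2$ is the closure of its interior. In particular $C(2)+C(2)$ contains an interval, where $C(2)$ is the set of numbers with partial quotients $1$ and $2$. We deduce that the Lagrange spectrum contains an interval below $\sqrt{12}$.
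\end{abstract}
\maketitle

\section{Introduction}

Let $K_1,K_2\subset\R$ be dynamically defined Cantor sets, set $K=K_1\times K_2$, and assume that $s=\dim_HK_1+\dim_HK_2>1$. By Marstrand's theorems (see Chapters 9 and 10 of \cite{Ma}), in almost every direction a family of lines of positive measure meets $K$ in dimension $s-1$. This says nothing about a prescribed direction, and it does not provide an open family of lines meeting $K$. Both are needed in order to find an interval in $K_1+K_2$, which is the set of $z$ for which the line $x+y=z$ meets $K$.

Our starting point is the work of Rapaport \cite{Ra}. By following a slice under renormalization, he related the Hausdorff measure of typical slices to the densities of the projected measures in all directions. For linear Cantor sets there can be a dense set of directions with singular projections \cite{NPS}, and he used this to show that the typical slices of certain products are null in their dimension. Statements which hold in every direction are now known, in various settings, for the dimension of projections \cite{HS}, for upper bounds on slices \cite{Sh,Wu,SU}, and for absolute continuity \cite{JS,ARW}. They do not yield an open family of nonempty slices.

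Palis conjectured that a generic sum of dynamically defined Cantor sets is either null or contains an interval (see \cite{PT}), and this was proven by Moreira and Yoccoz \cite{MY}. Their proof perturbs the Cantor sets, so it cannot be applied to a given pair. For a given pair the classical tool is thickness (see \cite{Ha,As}), which requires more than $s>1$. The standard test case is the set $C(2)$ of numbers whose partial quotients are $1$ and $2$, which has dimension $0.5312\ldots$ \cite{JP}. Moreira \cite{Mo} showed that $\dim_H(C(2)+C(2))=1$. It has been conjectured that this sum contains an interval, and that so does the part of the Lagrange spectrum below $\sqrt{12}$ (see \cite{MM}). To our knowledge both conjectures have remained open.

In Theorem \ref{T1} below we treat every pair of continued fraction Cantor sets with $s>1$, in every non-principal direction. The two conjectures are obtained in Corollaries \ref{C2} and \ref{C3}.

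We slice $K$ by graphs of M\"obius maps. Renormalization then defines a directed graph on a compact subset of $PGL_2(\R)$. Reversing continued fractions reverses the edges, so the incoming edges are counted by slices, just as the outgoing ones are. This symmetry is absent for linear Cantor sets. Together with Bourgain's projection theorem it implies that the renormalizations of any single map, which is not too close to a rational one, mostly avoid any set of dimension less than $3$. We use this estimate twice: first to remove the slices which are too large, and then to construct an open set of maps which can be renormalized forever.

Several of the ideas are borrowed. Recurrent sets of relative positions come from \cite{MY}. The scheme of a closing lemma followed by a gain of dimension is that of effective equidistribution, as in \cite{LMW}. Lemma \ref{Ldrift} is a Margulis inequality in the spirit of \cite{EMM}, and Lemma \ref{Lgain} adapts the multislicing argument of B\'enard and He \cite{BH} to a walk whose permitted steps depend on its position.

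Section \ref{S2} contains the statements. The main estimate is established in Section \ref{S3}, the results on slices in Section \ref{S4}, and those on the Lagrange spectrum in Section \ref{S5}.

\section{\label{S2}Statement of the results}

\subsection{Slices of products of Gauss--Cantor sets}

A \emph{word} is a finite string of positive integers. An \emph{alphabet} is a finite set $\Lambda$ of at least two words, none of which is a prefix of another. Let $\Lambda^*$ be the set of finite concatenations of members of $\Lambda$. The \emph{Gauss--Cantor set} $K(\Lambda)$ consists of all $[0;a_1,a_2,\ldots]$ for which $a_1a_2\ldots$ is an infinite concatenation of members of $\Lambda$. Thus $C(2)=K(\{1,2\})$.

\begin{thm}\label{T1}
Let $K_1,K_2$ be Gauss--Cantor sets with $s=\dim_HK_1+\dim_HK_2>1$. Let $O\subset\R^2$ be an open set which meets $K_1\times K_2$, and let $F:O\to\R$ be a $C^1$ function whose two partial derivatives vanish nowhere. Then for each $0<\epsilon<s-1$ there is a nonempty open interval $Z$ such that
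\[
\dim_H\big((K_1\times K_2)\cap F^{-1}(z)\big)\ge s-1-\epsilon\quad\text{for every }z\in Z.
\]
\end{thm}

\begin{cor}\label{C1}
For $K_1,K_2$ as above and every $\lambda\ne0$, the set $K_1+\lambda K_2$ is the closure of its interior. The same holds for $\{xy:x\in K_1,\,y\in K_2\}$.
\end{cor}

\begin{cor}\label{C2}
The set $C(2)+C(2)$ contains an interval.
\end{cor}

\begin{rem*}
If $s<1$ then these sets are Lebesgue null, so the threshold is sharp. We say nothing about the case $s=1$, and the proof does not locate an explicit interval.
\end{rem*}

\subsection{The Lagrange spectrum}

For a sequence $\omega=(\omega_j)_{j\in\Z}$ of positive integers set
\[
\lambda_j(\omega)=[\omega_j;\omega_{j+1},\ldots]+[0;\omega_{j-1},\omega_{j-2},\ldots].
\]
By Perron's formula, the Lagrange spectrum $L$ is the set of finite values of $\limsup_{j\to\infty}\lambda_j(\omega)$. Let $\Sigma(\Lambda)$ be the compact shift invariant set of all bi-infinite concatenations of members of $\Lambda$, and let $m(\Lambda)$ be the maximum of $\lambda_0$ on $\Sigma(\Lambda)$.

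\begin{thm}\label{T2}
If $\dim_HK(\Lambda)>\frac12$, then $L\cap(-\infty,m(\Lambda)]$ contains an interval.
\end{thm}

\begin{cor}\label{C3}
The set $L\cap(3,\sqrt{12})$ contains an interval.
\end{cor}

\begin{rem*}
Let $D(\ell)$ be the dimension of $\{[0;\omega_1,\omega_2,\ldots]:\sup_j\lambda_j(\omega)\le\ell\}$. It is shown in \cite{Mo} that $\dim_H(L\cap(-\infty,\ell))=\min\{1,2D(\ell)\}$, and that for $\ell>3$ the number $D(\ell)$ is the supremum of $\dim_HK(\Lambda)$ over alphabets with $m(\Lambda)<\ell$. Hence $L\cap(-\infty,\ell)$ contains an interval when $D(\ell)>\frac12$, and does not when $D(\ell)<\frac12$. The function $D$ first reaches $\frac12$ at $3.334384\ldots$ \cite{MMPV}.
\end{rem*}

\section{\label{S3}Proof of the main estimate}

\subsection{\label{S31}Preliminaries}

For a word $u=a_1\ldots a_k$ set
\[
M_u=\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\cdots\begin{pmatrix}0&1\\1&a_k\end{pmatrix}.
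\]
Let $\varphi_u$ be the corresponding M\"obius map, let $I_u=\varphi_u[0,1]$, let $q_u$ be the lower right entry of $M_u$, and let $u^T$ be the reversed word. Then $M_{u^T}=M_u^T$, $\|M_u\|\asymp q_u=q_{u^T}$ and $q_uq_v\le q_{uv}\le2q_uq_v$. On $[0,1]$ we have $|\varphi_u'|\asymp q_u^{-2}$ and $|\varphi_u''|\le2|\varphi_u'|$.

We recall some standard facts (see Chapter 4 of \cite{PT}). The dimension $d\in(0,1)$ of $K(\Lambda)$ is determined by $\sum_{u\in\Lambda^n}q_u^{-2d}\asymp1$. The normalized restriction $\mu$ of $\mathcal H^d$ to $K(\Lambda)$ is Ahlfors regular, and $\mu(\varphi_uE)\asymp q_u^{-2d}\mu(E)$ for $u\in\Lambda^*$ and $E\subset K(\Lambda)$.

For $d'<d$ the sums $\sum_{u\in\Lambda^n}q_u^{-2d'}$ grow exponentially, while any alphabet $\Lambda'$ with $\sum_{u\in\Lambda'}q_u^{-2d'}\ge4$ has dimension at least $d'$. Hence for fixed $a,b\in\Lambda^*$,
\begin{equation}\label{Eapprox}
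\dim_HK(\{aub:u\in\Lambda^n\})\to d\quad\text{as }n\to\infty.
\end{equation}
This remains true if we keep only the words $u$ of one suitably chosen length, since there are $O(n)$ lengths. Call an alphabet \emph{uniform} if its words have a common even length. By concatenating pairs of words, the approximating alphabets can be made uniform. If $\Lambda$ is uniform then so is $\Lambda^T=\{u^T:u\in\Lambda\}$, and it has the same dimension.

From now on $\Lambda_1,\Lambda_2$ are uniform alphabets, with sets $K_i$, dimensions $d_i$ and measures $\mu_i$, and $s=d_1+d_2$. Implied constants may depend on the alphabets and on fixed parameters. A term $o(1)$ tends to $0$ with the scale, uniformly in the points and sets involved. We write $N_\delta(E)$ for the least number of $\delta$-balls needed to cover $E$.

Let $G=PGL_2(\R)$, represented by matrices of determinant $\pm1$. Equip $G$ with a left invariant Riemannian metric and with its bi-invariant Haar measure $|\cdot|$, and set $\Omega(R)=\{g:\|g\|\le R\}$. Distances in $\R\cup\{\infty\}$ are measured by identifying it with $\R/\Z$, so that rotations act as translations. For $g\in G$ and $w=(u,v)\in\Lambda_1^*\times\Lambda_2^*$ set
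\[
g_w=M_u^{-1}gM_v\quad\text{and}\quad y_w=\varphi_v(0).
\]
Pairs are concatenated coordinatewise, so that $g_{ww'}=(g_w)_{w'}$. We identify the Lie algebra of $G$ with $\R^3$, viewed as the space of vector fields $X(y)$ which are polynomials of degree at most $2$. Since $\|\Ad(M_v)^{\pm1}\|=O(q_v^2)$, the map $g\mapsto g_w$ and its inverse are $O(q_v^2)$-Lipschitz.

\begin{lem}\label{Lgeom}
There is $R_0\geq 2$, depending only on $\Lambda_2$, such that for each compact $\Omega'\subset G$ the following holds with some $C$, for all $g\in\Omega'$.

(i) If $g_{(u,v)}\in\Omega'$, then $q_u\asymp q_v$ and $\dist(\varphi_u(0),g\varphi_v(0))\le Cq_u^{-2}$. Given $g$, each of $u,v$ determines the other up to $C$ choices.

(ii) If $u\in\Lambda_1^*$, $q_u\ge C$, $y\in K_2$ and $\dist(gy,I_u)\le q_u^{-2}$, then there is $v\in\Lambda_2^*$ with $y\in\varphi_vK_2$ and $g_{(u,v)}\in\Omega(R_0)$.

(iii) If $g_{(u,v)}\in\Omega'$ and $u=u_1u_2$ in $\Lambda_1^*$ with $q_{u_1},q_{u_2}\ge C$, then $v=v_1v_2$ in $\Lambda_2^*$ with $g_{(u_1,v_1)}\in\Omega(R_0)$.
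\end{lem}

\emph{Proof:} (i) From $gM_v=M_ug_{(u,v)}$ we get $q_u\asymp q_v$ and $\det(M_ue_2,gM_ve_2)=O(1)$, which gives the distance bound. The last claim holds since the intervals $I_v$ with lengths in a range of bounded ratio have bounded overlap, and likewise for $I_u$.

(ii) Let $\xi$ be a unit vector representing $gy$. If $y=\varphi_v(y')$ with $y'\in K_2$, then $\ell_v=\|gM_v(y',1)^T\|$ lies between $q_v\|g(y,1)^T\|$ and twice this number. So we may choose $v$ with $\ell_v\asymp q_u$, where the constants depend only on $\Lambda_2$. The columns of $gM_v$ have length at most $\ell_v+O(\|g\|/q_v)\le2\ell_v$, and their components orthogonal to $\xi$ are at most $1/\ell_v$. The columns of $M_u$ have length at most $2q_u$, and their components orthogonal to $\xi$ are at most an absolute constant times $1/q_u$. Hence the entries $\pm\det(M_ue_i,gM_ve_j)$ of $g_{(u,v)}$ are bounded in terms of $\Lambda_2$.

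(iii) By (i), we can apply (ii) to $u_1$ and any $y\in\varphi_vK_2$, once $C$ is large. The resulting word $v_1$ has $q_{v_1}\asymp q_{u_1}$, which is much smaller than $q_v$. So it is a prefix of $v$. $\square$

Take $R_0$ which serves both $\Lambda_2$ and $\Lambda_2^T$. Set $\Omega=\Omega(R_0+2)$ and $c_1=4\max_{u\in\Lambda_1}q_u^2$, and for $g\in\Omega$ and $0<\rho\le1$ define
\[
\W(g,\rho)=\{w=(u,v)\in\Lambda_1^*\times\Lambda_2^*\::\:1\le\rho q_u^2\le c_1\text{ and }g_w\in\Omega\}.
\]
Every infinite concatenation of members of $\Lambda_1$ has a prefix $u\in\Lambda_1^*$ with $1\le\rho q_u^2\le c_1$. So by Lemma \ref{Lgeom}, for small $\rho_1,\rho_2$ each $w\in\W(g,\rho_1\rho_2)$ can be \emph{cut} as $w_1w_2$, where $w_1\in\W(g,\rho_1)$ and $w_2\in\W(g_{w_1},\rho_2')$ for one of $O(1)$ numbers $\rho_2'\asymp\rho_2$. The estimates below are unaffected by changing a scale by a bounded factor, so when the number of cuts is bounded we write $\rho_2$ for $\rho_2'$.

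Let $t(\Lambda_1,\Lambda_2)$ be the larger of the two values taken by
\[
\limsup_{\rho\downarrow0}\frac{\log\sup_{g\in\Omega}\#\W(g,\rho)}{\log(1/\rho)}
\]
for $(\Lambda_1,\Lambda_2)$ and for $(\Lambda_1^T,\Lambda_2^T)$. It is at most $1$ by Lemma \ref{Lgeom}(i).

For $D\ge1$ let $\Gamma_D\subset G$ be the set of elements represented by an integer matrix with $0<|\det|\le D$. It is invariant under the maps $g\mapsto g_w$ and their inverses. It is $c/D$-separated for an absolute $c>0$, because the quotient of two distinct members is represented by a non-scalar integer matrix with $|\det|\le D^2$. We can now state the main estimate.

\begin{thm}\label{T3}
Let $0<t_0<1$ and $0<\alpha<3$. There is $A\ge1$ such that for each $A'\ge1$, and each sufficiently large $J$, there is $\eta>0$ with the following property. Let $\Lambda_1,\Lambda_2$ be uniform alphabets, let $t\ge\max\{t_0,t(\Lambda_1,\Lambda_2)\}$, and let $\delta$ be small enough. If
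\[
g\in\Omega,\quad\dist(g,\Gamma_{\delta^{-A}})\ge\delta^{A'},\quad\rho\asymp\delta^J\quad\text{and}\quad N_\delta(E)\le\delta^{-\alpha},
\]
then $\#\{w\in\W(g,\rho):g_w\in E\}\le\delta^\eta\rho^{-t}$.
\end{thm}

It is essential that $A$, $J$ and $\eta$ do not depend on the alphabets or on $t$. Only the required smallness of $\delta$ does. For the rest of this section $t_0$ and $t$ are as in the theorem, and $\kappa=t_0/8$.

\subsection{Auxiliary lemmas}

\begin{lem}\label{Lcount}
Let $Q\subset\Omega$ have diameter $O(\rho)$.

(i) For an interval $I$ with $\rho\le|I|\le1$, at most $\rho^{-t-o(1)}|I|^t$ pairs $w\in\bigcup_{g\in Q}\W(g,\rho)$ satisfy $y_w\in I$.

(ii) There are at most $\rho^{-t-o(1)}$ pairs $w$ such that $w\in\W(g,\rho)$ and $g_w\in Q$ for some $g\in\Omega$.
\end{lem}

\emph{Proof:} (i) Fix $h\in Q$. For all the pairs in question $h_w$ lies in a fixed compact set. If $|I|=O(\rho)$ there are $O(1)$ of them. Otherwise use Lemma \ref{Lgeom}(iii) to cut $w$ twice, at a scale comparable to $|I|$ and at a bounded distance from its end, so that both intermediate maps lie in $\Omega$. By Lemma \ref{Lgeom}(i) there are $O(1)$ choices for the first and last pieces. By the definition of $t(\Lambda_1,\Lambda_2)$ there are at most $(|I|/\rho)^t\rho^{-o(1)}$ choices for the middle one.

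(ii) The involution $g^*=(g^T)^{-1}$ preserves $\Omega$, and $g^*=((g_w)^*)_{(u^T,v^T)}$ for $w=(u,v)$. So the claim is part (i) for $(\Lambda_1^T,\Lambda_2^T)$, the set $Q^*$ and $I=[0,1]$. $\square$

\begin{lem}\label{Lclose}
Let $\rho$ be small, and let $g\in\Omega$ satisfy $\dist(g,\Gamma_{\rho^{-7}})>\rho^{15}$. Then each ball of radius $\rho^{20}$ contains $g_w$ for only $O(\log^2(1/\rho))$ pairs $w\in\W(g,\rho)$.
\end{lem}

\emph{Proof:} Fix one such pair $(u_0,v_0)$. For each such pair $w=(u,v)$ set $S_w=M_uM_{u_0}^{-1}$ and $S'_w=M_vM_{v_0}^{-1}$. These lie in $SL_2(\Z)$, have norm $O(1/\rho)$, and satisfy $\|gS'_w\mp S_wg\|=O(\rho^{19})$ for a suitable sign.

Assume that two of the matrices $S'_w$ do not commute. The two corresponding expressions $YS'_w\mp S_wY$ define a linear map $T:\R^4\to\R^8$ of the $2\times2$ matrix $Y$, with integer coefficients of size $O(1/\rho)$. The product of its nonzero singular values is at least $1$, so each of them is at least $c\rho^3$. Hence $g$ is within $O(\rho^{16})$ of some $Y_0\in\ker T$, which must be invertible. For $Y\in\ker T$ the matrix $Y_0^{-1}Y$ commutes with two non-commuting $2\times2$ matrices, so it is scalar. Thus $\ker T$ is a line, and by Cramer's rule it contains a nonzero integer matrix with entries $O(\rho^{-3})$. This contradicts the assumption on $g$.

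So the matrices $S'_w$ commute. Then either there are at most six of them, or they have a common fixed point $z\in\R\cup\{\infty\}$. In the latter case $\varphi_v^{-1}(z)$ is the same point for all our words $v=a_1\ldots a_k$. Set $z_0=z$ and $z_i=1/z_{i-1}-a_i$, so that this point is $z_k$. Let $j$ be the first index with $z_j\notin[0,1]$, or $j=k+1$ if there is none. If $j\geq1$ then $z\in I_{a_1\ldots a_{j-1}}$, which leaves at most two choices for these digits. Further $z_{j+1}<0$, $z_{j+2}<-1$, and $-a_i-1<z_i<-a_i$ for $i\ge j+3$, so $z_k$ determines $a_k,\ldots,a_{j+3}$. Since the digits are bounded, each $(j,k)$ accounts for $O(1)$ words. As $k=O(\log(1/\rho))$, the lemma follows from Lemma \ref{Lgeom}(i). $\square$

We shall use twice the following elementary fact. If $X$ is a nonzero polynomial of degree at most $2$, then
\begin{equation}\label{Equad}
\{y\in[0,1]:|X(y)|\le r|X|\}\text{ is covered by two intervals of length }O(r^{1/2}).
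\end{equation}

\begin{lem}\label{Ldrift}
Set $V_D(g)=\dist(g,\Gamma_D)^{-\kappa}$ and fix $J\ge1$. Uniformly in $D\ge1$ and $g\in\Omega$,
\[
\sum_{w\in\W(g,\delta^J)}V_D(g_w)\le\delta^{-tJ-o(1)}\big(\delta^{\kappa J/2}V_D(g)+(D/\delta)^\kappa\big).
\]
\end{lem}

\emph{Proof:} Assume first that $J=1$, and let $c>0$ be a small constant. The pairs with $\dist(g_w,\Gamma_D)\ge c\delta/D$ are accounted for by the second term. For any other $w=(u,v)$, write the member of $\Gamma_D$ nearest to $g_w$ as $h_w=g_w\exp Y$. Then $h\in\Gamma_D$ and $h=g\exp X$, where $X=\Ad(M_v)Y=O(c/D)$. By the separation of $\Gamma_D$, the point $h$ is the one nearest to $g$, so $X$ does not depend on $w$.

We have $|X|=O(|Y|/\delta)$ and $|X(y_w)|=|\varphi_v'(0)Y(0)|=O(\delta|Y|)$. Hence $V_D(g_w)=O(\delta^{-\kappa}V_D(g))$ always, and $V_D(g_w)=O(\delta^{\kappa/2}V_D(g))$ unless $|X(y_w)|\le\delta^{1/2}|X|$. By (\ref{Equad}) and Lemma \ref{Lcount}, the latter happens for at most $\delta^{-t+t/4-o(1)}$ pairs. Since $t/4-\kappa\ge\kappa$, the case $J=1$ follows. For general $J$, cut $w$ into $\lceil J\rceil$ pieces of scale $\delta^{J/\lceil J\rceil}\ge\delta$ and iterate. $\square$

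The next statement is Bourgain's projection theorem \cite{Bo}, in the form given in Theorem 1 of \cite{He}, for lines in $\R^3$.

\begin{thm}\label{TB}
Given $0<\alpha<3$ and $\beta>0$ there is $\epsilon>0$ such that the following holds for small $\delta$. Let $P$ be a subset of the unit ball of $\R^3$ with $N_\delta(P)\ge\delta^{-\alpha+\epsilon}$, and let $\nu$ be a probability measure on the unit sphere. Assume that for all $r\ge\delta$, $X\in\R^3$ and unit vectors $\xi$,
\[
N_\delta(P\cap B(X,r))\le\delta^{-\epsilon}r^\beta N_\delta(P)\quad\text{and}\quad\nu\{e:|\langle e,\xi\rangle|\le r\}\le\delta^{-\epsilon}r^\beta.
\]
Then for all $e$ outside a set of $\nu$-measure at most $\delta^\epsilon$, every $P'\subset P$ with $N_\delta(P')\ge\delta^\epsilon N_\delta(P)$ satisfies $N_\delta(\langle e,P'\rangle)\ge\delta^{-\alpha/3-\epsilon}$.
\end{thm}

For $y\in[0,1]$ set $\pi_y^1X=X(y)$ and $\pi_y^2X=(X(y),X'(y))$. Fix $C\ge1$. In the next lemma $\theta$ is a measure of mass at most $1$ on $B(0,C)\subset\R^3$, and $\sigma$ is a finitely supported measure on $[0,1]$. Call $(X,y)$ \emph{$(k,\lambda)$-heavy} if $\theta\{Y:|\pi_y^k(Y-X)|\le C\delta\}>\lambda$. Call $\sigma$ \emph{$\epsilon$-spread} if $\sigma(I)\le\delta^{-\epsilon}|I|^{t_0}$ for all intervals with $|I|\ge\delta$.

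\begin{lem}\label{Lproj}
Let $0<\tau<1$ and $0<\alpha<3$. There are $\epsilon_1=\epsilon_1(\tau,t_0)$ and $\epsilon_2=\epsilon_2(\alpha,t_0)$ in $(0,1)$ such that for small $\delta$:

(i) If $\sigma$ is $\epsilon_1$-spread and $\theta(B(X,\delta))\le a$ for all $X$, then for $k=1,2$ the $(k,\delta^{-\tau}a^{k/3})$-heavy pairs have $\theta\times\sigma$-measure at most $\delta^{\epsilon_1}$.

(ii) If $\sigma$ is $\epsilon_2$-spread and $\theta(B(X,r))\le\delta^{-\epsilon_2}r^\alpha$ for all $X$ and $r\ge\delta$, then the $(1,\delta^{\alpha/3+\epsilon_2})$-heavy pairs have $\theta\times\sigma$-measure at most $\delta^{\epsilon_2}$.
\end{lem}

\emph{Proof:} Let $H_y$ be the set of $X$ for which $(X,y)$ is $(k,\lambda)$-heavy. Since $\theta$ has mass at most $1$, we have $N_\delta(\pi_y^kH_y)=O(1/\lambda)$.

(i) Let $y_1,y_2,y_3$ be $\delta^\beta$-separated. We claim that, for an absolute constant $C'\geq1$,
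\[
N_\delta(H_{y_1}\cap H_{y_2}\cap H_{y_3})=O(\delta^{-C'\beta}\lambda^{-3/k}).
\]
For $k=1$ this follows from Lagrange interpolation. For $k=2$ use coordinates with respect to the basis $(y-y_i)^2$, $i=1,2,3$. This distorts distances by $\delta^{-O(\beta)}$, and $\pi_{y_i}^2X$ determines all coordinates of $X$ but the $i$th. So the claim follows from the Loomis--Whitney inequality.

With $\beta=\tau/C'$ and $\lambda=\delta^{-\tau}a^{k/3}$ the intersection has $\theta$-mass $O(\delta^{\tau/2})$. The triples which are not separated have $\sigma^3$-measure $O(\delta^{\beta t_0-3\epsilon_1})$. By H\"older's inequality,
\[
\Big(\int\theta(H_y)\,d\sigma\Big)^3\le\int\theta(H_{y_1}\cap H_{y_2}\cap H_{y_3})\,d\sigma^3=O(\delta^{\tau/2-3\epsilon_1}+\delta^{\beta t_0-3\epsilon_1}),
\]
which proves (i) when $\epsilon_1$ is small.

(ii) Let $10\epsilon$ be the constant of Theorem \ref{TB} for $\beta=\min\{\alpha,t_0/2\}$, which we may take less than $1$. Set $\epsilon_2=\epsilon$, and assume that $\int\theta(H_y)\,d\sigma>\delta^\epsilon$. By pigeonholing there is a union $P$ of $\delta$-cubes, whose masses agree up to a factor $2$, with $\int\theta(P\cap H_y)\,d\sigma\ge\delta^{2\epsilon}$. Then $\theta(P)\ge\delta^{3\epsilon}$, and so
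\[
N_\delta(P)\ge\delta^{-\alpha+5\epsilon}\quad\text{and}\quad N_\delta(P\cap B(X,r))\le\delta^{-5\epsilon}r^\alpha N_\delta(P).
\]
The set $\mathcal Y=\{y:\theta(P\cap H_y)\ge\delta^{4\epsilon}\}$ satisfies $\sigma(\mathcal Y)\ge\delta^{3\epsilon}$, and $N_\delta(P\cap H_y)\ge\delta^{5\epsilon}N_\delta(P)$ for $y\in\mathcal Y$. Let $\nu$ be the distribution of the direction of $(1,y,y^2)$ under the normalized restriction of $\sigma$ to $\mathcal Y$. By (\ref{Equad}), Theorem \ref{TB} applies after a bounded rescaling. It gives $y\in\mathcal Y$ with $N_\delta(\pi_y^1H_y)\ge\delta^{-\alpha/3-9\epsilon}$, which contradicts $N_\delta(\pi_y^1H_y)=O(\delta^{-\alpha/3-\epsilon})$. $\square$

\begin{lem}\label{Lgain}
Let $0<\alpha<3$. There is $\epsilon=\epsilon(\alpha,t_0)>0$ such that the following holds for small $\delta$. Let $\theta$ be a measure of mass at most $1$ on $\Omega$, with $\theta(B(g,r))\le\delta^{-\epsilon}r^\alpha$ for all $g$ and $r\ge\delta^3$. If $N_{\delta^2}(E)\le\delta^{-2\alpha-2\epsilon}$, then
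\[
\int\#\{w\in\W(g,\delta):g_w\in E\}\,d\theta(g)\le\delta^{-t+\epsilon}.
\]
\end{lem}

\emph{Proof:} Take $\epsilon_2$ from Lemma \ref{Lproj}, set $\tau=\epsilon_2/100$, take the corresponding $\epsilon_1$, and set $\epsilon=\min\{\tau,\epsilon_1\}/2$.

We first describe the preimage of a small ball. Let $w=(u,v)$ with $q_v^{-2}\asymp\delta$, write $y=y_w$, and assume $\dist(g_w,\tilde g_w)=O(\delta^2)$. Then $h=g^{-1}\tilde g$ equals $\varphi_vk\varphi_v^{-1}$, with $k$ within $O(\delta^2)$ of the identity. Therefore
\[
\dist(g,\tilde g)=O(\delta),\qquad h(y)=y+O(\delta^3),\qquad h'(y)=1+O(\delta^2).
\]
If $g=g_0\exp X$ and $\tilde g=g_0\exp\tilde X$ with $X,\tilde X=O(r)$, then $h=\mathrm{id}+\tilde X-X+O(r^2)$ in $C^1[0,1]$. Hence
\begin{equation}\label{Ebox}
\pi_y^2(\tilde X-X)=O(\delta^2)\text{ if }r=\delta,\qquad\pi_y^1(\tilde X-X)=O(\delta^3)\text{ if }r=\delta^2.
\end{equation}

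Using grids in finitely many charts, partition $\Omega$ into cells $Q$ of diameter $O(\delta)$, and these into cells $Q'$ of diameter $O(\delta^2)$. The cells with $\theta(Q')<\delta^7$ have total mass $O(\delta)$ and can be ignored. At the cost of a factor $O(\log(1/\delta))$ we may then assume that for some $m$ each $\theta(Q')$ is either $0$ or in $[m,2m]$. Note that $\theta(Q)=O(\delta^{\alpha-\epsilon})$ and $m=O(\delta^{2\alpha-\epsilon})$.

Let $\sigma_Q$ give mass $\delta^t$ to $y_w$ for each $w\in\bigcup_{g\in Q}\W(g,\delta)$. It is $\epsilon$-spread by Lemma \ref{Lcount}(i). We apply Lemma \ref{Lproj}, with $\sigma_Q$ and a large $C$, to the normalized restrictions of $\theta$ to $Q$ and to each $Q'\subset Q$. These are written in exponential coordinates based in the cell, and magnified by $\delta^{-1}$ and $\delta^{-2}$ respectively.

In $Q$ we use part (i) with $k=2$ and $a\asymp m/\theta(Q)$. In $Q'$ we distinguish two cases. If $m\le\delta^{2\alpha+30\tau}$ we use part (i) with $k=1$ and $a\asymp\delta^{3\alpha-\epsilon}/m$. Otherwise the magnified measure gives mass $O(\delta^{-\epsilon-30\tau}r^\alpha)$ to $r$-balls, and we use part (ii). Call $(g,w)$ exceptional if $(g,y_w)$ is heavy in one of these applications. The exceptional pairs contribute $O(\delta^{-t+2\epsilon})$ to the integral.

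Now fix $w$ and a $\delta^2$-ball $B$. Let $S$ be the set of $g$ for which $w\in\W(g,\delta)$, $g_w\in B$ and $(g,w)$ is not exceptional. It meets $O(1)$ cells $Q$. By the first estimate in (\ref{Ebox}), the cells $Q'\subset Q$ which meet $S$ have total mass $O(\delta^{-\tau}\theta(Q)^{1/3}m^{2/3})$. So the number of those with positive mass is
\[
O\big(\delta^{-\tau}(\delta^{\alpha-\epsilon}/m)^{1/3}\big).
\]
By the second estimate in (\ref{Ebox}), $\theta(S\cap Q')$ is $O(\delta^{-\tau}m^{2/3}\delta^{\alpha-\epsilon/3})$ in the first case, and $O(m\delta^{\alpha/3+100\tau})$ in the second. Multiplying, we obtain $\theta(S)\le\delta^{2\alpha+7\tau}$ in both cases.

By Lemma \ref{Lcount}(ii), for each $B$ there are at most $\delta^{-t-o(1)}$ pairs $w$ with $S\ne\emptyset$. Summing over a cover of $E$, we find that the pairs which are not exceptional contribute at most $\delta^{-t+7\tau-2\epsilon-o(1)}$. This proves the lemma. $\square$

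\subsection{Proof of Theorem \ref{T3}}

Fix $t_0$, and call $\alpha>0$ admissible if the statement of the theorem holds for it.

We first show that $\alpha=t_0/40$ is admissible, with $A=1$. Let $J\ge2A'+1$, write $\delta=r^{20}$, and cut $w=w_1w_2$ with $w_1\in\W(g,\rho_1)$, where $\rho_1=r^{20J-1}$. Apply Lemma \ref{Ldrift} at the scale $r$, with $D=r^{-7}$. Since $V_D(g)\le r^{-20\kappa A'}$, it gives
\[
\sum_{w_1}V_D(g_{w_1})\le\rho_1^{-t}r^{-8\kappa-o(1)}.
\]
So at most $\rho_1^{-t}r^{7\kappa-o(1)}$ pairs $w_1$ satisfy $\dist(g_{w_1},\Gamma_D)\le r^{15}$, and each of them has at most $r^{-t-o(1)}$ continuations $w_2$. By Lemma \ref{Lclose}, every other $w_1$ has at most $\delta^{-\alpha-o(1)}\le r^{-t+t_0/2-o(1)}$ continuations which end in $E$. The claim follows with $\eta=t_0/100$.

Let $\alpha_*$ be the supremum of the admissible numbers, and assume by contradiction that $\alpha_*<3$. Let $\epsilon=\epsilon(\alpha_*,t_0)$ be as in Lemma \ref{Lgain}. Choose an integer $n\ge10/\epsilon$ and an admissible $\alpha>\alpha_*-\epsilon/10$, with its constant $A$. We shall show that $\alpha_*+\epsilon$ is admissible with the constant $2A$. It is convenient to denote the small scale by $\delta^2$. So assume that
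\[
\dist(g,\Gamma_{\delta^{-4A}})\ge\delta^{2A'},\qquad\rho\asymp\delta^{2J},\qquad N_{\delta^2}(E)\le\delta^{-2\alpha_*-2\epsilon}.
\]
Cut $w=w_1w_2$ with $w_1\in\W(g,\rho_1)$, where $\rho_1=\delta^{2J-1}$.

Consider the scales $r=\delta^{j/n}$ with $1\le j\le3n$. At each of them $\dist(g,\Gamma_{r^{-A}})\ge r^{2nA'}$. So if $J$ is large, the admissibility of $\alpha$ gives $0<\eta_1<\epsilon$, independent of the alphabets and of $t$, such that
\begin{equation}\label{Eadm}
\#\{w_1:g_{w_1}\in E'\}\le\delta^{\eta_1}\rho_1^{-t}\quad\text{whenever }N_r(E')\le r^{-\alpha}.
\end{equation}
Place mass $\delta^{\eta_1/2}\rho_1^t$ at $g_{w_1}$ for each $w_1$. The total mass is at most $1$. For each of our scales $r$, partition $\Omega$ into grid cells of diameter comparable to, and less than, $r$. Discard the pairs $w_1$ which land in a cell of mass greater than $r^\alpha$. By (\ref{Eadm}), at most $3n\delta^{\eta_1}\rho_1^{-t}$ pairs are discarded. The remaining measure $\theta$ satisfies
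\[
\theta(B(h,r))=O(\delta^{-3/n}r^\alpha)\le\delta^{-\epsilon}r^{\alpha_*}\quad\text{for all }h\text{ and }\delta^3\le r\le1.
\]
Hence by Lemma \ref{Lgain},
\[
\#\{w\in\W(g,\rho):g_w\in E\}\le\rho_1^{-t}\delta^{-t-o(1)}\big(\delta^{\eta_1}+\delta^{\epsilon-\eta_1/2}\big)\le\delta^{\eta_1/3}\rho^{-t}.
\]
Thus $\alpha_*+\epsilon$ is admissible, which is the desired contradiction. $\square$

\section{\label{S4}Proof of the results on slices}

\subsection{Preliminaries}

We keep the notation of Section \ref{S3}, and assume that $s>1+t_0$. For small $r$ define $\psi_r(x)=r^{-1}\max\{1-|x|/r,0\}$ on $\R/\Z$, and set
\[
f_r(g)=\iint\psi_r(x-gy)\,d\mu_1(x)\,d\mu_2(y).
\]
This function is $O(r^{-2})$-Lipschitz on compact subsets of $G$, and its average over each coset $SO(2)g$ is $1$. It plays the role of the projected density in \cite{Ra}, and part (iii) of the next lemma corresponds to the renormalization formula used there.

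\subsection{Auxiliary lemmas}

\begin{lem}\label{Ldens}
(i) For each $R$ and $r'\le r$ we have $\int_{\Omega(R)}|f_r-f_{r'}|^2\,dg=O(r^{s-1})$.

Also, there is $C_0$ such that for $g\in\Omega$, $t\ge t(\Lambda_1,\Lambda_2)$ and small $\rho$:

(ii) $\#\W(g,\rho)=O(\rho^{1-s}f_{C_0\rho}(g))$ and $f_\rho(g)\le\rho^{s-1-t-o(1)}$.

(iii) $f_{\rho^2/C_0}(g)=O\big(\rho^{s-1}\sum_wf_\rho(g_w)\big)$, where the sum is over $w\in\W(g,\rho)$ with $g_w\in\Omega(R_0)$.
\end{lem}

\emph{Proof:} (i) Let $\chi\ge1_{\Omega(R)}$ be smooth, compactly supported and left $SO(2)$-invariant. By Parseval's identity on each coset, the integral is at most
\[
\sum_{n\ne0}|\hat\psi_r(n)-\hat\psi_{r'}(n)|^2\,|\hat\mu_1(n)|^2\int|\widehat{g\mu_2}(n)|^2\chi(g)\,dg.
\]
The first factor is $O(\min\{1,r|n|\}^2)$. Since $\mu_1$ is Ahlfors regular, $\sum_{|n|\le N}|\hat\mu_1(n)|^2=O(N^{1-d_1})$.

For $y,y'\in[0,1]$ consider the function $g\mapsto(gy-gy')/(y-y')$, where the numerator is the signed length of the image of $[y',y]$. It extends smoothly to $y=y'$ as $g'(y)$. It has no critical points, because $g\mapsto(gy,gy')$ for $y\ne y'$, and $g\mapsto g'(y)$, are submersions. Integrating by parts we get
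\[
\int|\widehat{g\mu_2}(n)|^2\chi\,dg=O\Big(\iint\frac{d\mu_2(y)\,d\mu_2(y')}{1+|n||y-y'|}\Big)=O(|n|^{-d_2}).
\]
Summing $N^{1-s}\min\{1,rN\}^2$ over dyadic $N$ gives (i).

(ii) The rectangles $I_u\times I_v$ with $(u,v)\in\W(g,\rho)$ have bounded overlap, and their $\mu_1\times\mu_2$-measure is comparable to $\rho^s$. By Lemma \ref{Lgeom}(i) they lie in $\{\dist(x,gy)=O(\rho)\}$. By Lemma \ref{Lgeom}(ii) they cover the points of $K_1\times K_2$ with $\dist(x,gy)\le\rho/c_1$. Both claims follow.

(iii) By Lemma \ref{Lgeom}(ii), each $(x,y)\in K_1\times K_2$ with $\dist(x,gy)\le\rho^2/C_0$ has the form $(\varphi_ux',\varphi_vy')$, where $(x',y')\in K_1\times K_2$ and $w=(u,v)$ appears in the sum. Since $\varphi_u^{-1}$ is $O(1/\rho)$-Lipschitz on the circle, $\dist(x',g_wy')\le\rho/2$ if $C_0$ is large. So the points belonging to $w$ have measure $O(\rho^{s+1}f_\rho(g_w))$, and (iii) follows. $\square$

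Slices of dimension greater than $s-1$ do occur, for instance the diagonal when $K_1=K_2$. The first application of Theorem \ref{T3} reduces this excess to an arbitrarily small amount, by slightly shrinking $K_1$.

\begin{lem}\label{Lthin}
Assume $d_1>d_2$ and let $\epsilon>0$. There are uniform alphabets $\Lambda_1'\subset\Lambda_1^*$, with $d_1'=\dim_HK(\Lambda_1')$ arbitrarily close to $d_1$, such that $t(\Lambda_1',\Lambda_2)\le d_1'+d_2-1+\epsilon$.
\end{lem}

\emph{Proof:} Assume that $t=t(\Lambda_1,\Lambda_2)>s-1+\epsilon$. We shall find $\beta=\beta(\epsilon,t_0)>0$ and alphabets $\Lambda_1'$, with $d_1'$ arbitrarily close to $d_1$, for which $t(\Lambda_1',\Lambda_2)\le t-\beta$. The lemma follows by repeating this at most $1/\beta$ times. Note that $\Omega$ stays the same throughout.

Let $E$ be the set of $h\in\Omega$ with $\#\W(h,\delta)>\delta^{-t+\epsilon/2}$. By Lemma \ref{Ldens}(ii), we have $f_{C\delta}\ge\delta^{-\epsilon/2}/C'$ on the $\delta$-neighbourhood of $E$, for suitable constants $C,C'$. Since $f_{C\delta}$ has bounded integral over compact sets, $N_\delta(E)\le\delta^{-3+\epsilon/4}$. Apply Theorem \ref{T3} with $\alpha=3-\epsilon/4$, $A'=A+3$ and a suitable $J\ge1$. Set
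\[
D=\delta^{-A},\qquad\rho=\delta^{J+1},\qquad U=1+\delta^{\kappa(A+2)}V_D.
\]
If $\dist(g,\Gamma_D)\ge\delta^{A+3}$, then by cutting off a last piece of scale $\delta$ we get
\[
\#\W(g,\rho)\le\rho^{-t-o(1)}(\delta^\eta+\delta^{\epsilon/2}).
\]
Otherwise $U(g)\ge\delta^{-\kappa}$, and so $\#\W(g,\rho)\le\rho^{-t-o(1)}\delta^\kappa U(g)$. In both cases Lemma \ref{Ldrift} gives $\sum_w(U(g_w)-1)\le\rho^{-t-o(1)}\delta^\kappa U(g)$. Hence for $\beta=\min\{\eta,\epsilon/2,\kappa\}/(2J+2)$ and small $\delta$,
\begin{equation}\label{Elyap}
\sum_{w\in\W(g,\rho)}U(g_w)\le\rho^{-t+\beta}U(g)\quad\text{for all }g\in\Omega.
\end{equation}
Fix $\delta$ for which this holds for the transposed alphabets as well.

Each $w\in\W(g,r)$ can be cut, from left to right, into at most $\log(c_1/r)/\log(1/\rho)$ pieces belonging to sets $\W(\cdot,\rho)$, followed by a remainder of bounded length. Iterating (\ref{Elyap}) gives
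\begin{equation}\label{Eiter}
\#\W(g,r)=O(r^{-t+\beta}U(g))\quad\text{for }g\in\Omega,\ 0<r\le1,
\end{equation}
and likewise for the transposed alphabets.

The set $\Gamma=\Gamma_D\cap\Omega(R_0+3)$ is finite, so $\bigcup_{h\in\Gamma}hK_2$ is compact and has dimension $d_2<d_1$. Thus there is $a\in\Lambda_1^*$ for which $I_a$ is disjoint from it. Similarly, there is $b\in\Lambda_1^*$ for which $I_{b^T}$ is disjoint from $\bigcup_{h\in\Gamma}hK(\Lambda_2^T)$. Set $\Lambda_1'=\{aub:u\in\Lambda_1^n\}$. By (\ref{Eapprox}), $d_1'\to d_1$ as $n\to\infty$.

If $g\in\Omega$ lies in a small fixed neighbourhood of $\Gamma$, then $gK_2$ is bounded away from $I_a$. So by Lemma \ref{Lgeom}(i), the set $\W(g,r)$ formed with $\Lambda_1'$ is empty for small $r$. On the rest of $\Omega$ the function $U$ is bounded, and this set has $O(r^{-t+\beta})$ members by (\ref{Eiter}). The same holds for the transposed alphabets, hence $t(\Lambda_1',\Lambda_2)\le t-\beta$. $\square$

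\begin{lem}\label{Lrec}
Let $\epsilon>0$ be small in terms of $t_0$, and assume that $t(\Lambda_1,\Lambda_2)\le s-1+\epsilon$. Then for each small $\rho$ there are $\zeta>0$ and a set $\mathcal R\subset\Omega$, which meets both components of $G$, such that
\[
\#\{w\in\W(g,\rho):B(g_w,\zeta)\subset\mathcal R\}\ge\rho^{1-s+2\epsilon}\quad\text{for each }g\in\mathcal R.
\]
\end{lem}

\emph{Proof:} Apply Theorem \ref{T3} with $\alpha=3-t_0/6$, $A'=A+1$ and a large integer $J\ge A'$. Set $\gamma=\min\{\eta,\kappa\}/(10J)$, which depends only on $t_0$, and assume $\epsilon\le\gamma/4$. Set
\[
t=s-1+\epsilon,\qquad\delta=\rho^5,\qquad D=\delta^{-A},\qquad\zeta=\rho^{5J+6}.
\]
For a small constant $0<\tau<\frac12$, independent of $\rho$, define
\begin{align*}
\mathcal G&=\{g\in\Omega(R_0+1):f_\rho(g)\ge\tau\},\\
\mathcal D&=\{g\in\Omega:\dist(g,\Gamma_D)\ge\delta^{A'}\},\\
\mathcal B_0&=\{g\in\Omega(R_0+1):|f_{C_0\rho}(g)-f_\rho(g)|+|f_{\rho^2/C_0}(g)-f_\rho(g)|>\tau/2\}.
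\end{align*}
Inductively, let $\mathcal B_{n+1}$ be the set of $g\in\Omega$ for which at least $\rho^{-t+\gamma}$ pairs $w\in\W(g,\rho)$ satisfy $\dist(g_w,\mathcal B_n)\le\zeta$. We shall show that the lemma holds with
\[
\mathcal R=(\mathcal G\cap\mathcal D)\setminus(\mathcal B_0\cup\ldots\cup\mathcal B_{5J}).
\]

Let $E\subset\Omega$ be the $\delta$-neighbourhood of $\mathcal B_0$. The functions defining $\mathcal B_0$ are $O(\rho^{-4})$-Lipschitz, so by Lemma \ref{Ldens}(i) the $\delta$-neighbourhood of $E$ has measure $O(\rho^{t_0})$. In particular $N_\delta(E)\le\delta^{-\alpha}$.

Let $g\in\mathcal B_n$ with $1\le n\le5J$. Each step magnifies errors by $O(1/\rho)$, and $\rho^{-n}\zeta\le\rho\delta$. So there are at least $\rho^{n(-t+\gamma)}$ sequences $(w_1,\ldots,w_n)$ of steps of scale $\rho$ with $g_{w_1\ldots w_n}\in E$. Each concatenation arises from $O(1)$ sequences. Hence for one of $O(1)$ numbers $\rho'\asymp\rho^n$,
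\begin{equation}\label{Emany}
\#\{w\in\W(g,\rho'):g_w\in E\}\ge c\rho^{n(-t+\gamma)}.
\end{equation}
Since $J\gamma<\eta$, Theorem \ref{T3} shows that
\begin{equation}\label{Eempty}
\mathcal B_{5J}\cap\mathcal D=\emptyset.
\end{equation}

We next check that $\mathcal R$ meets both components. By the invariance of Haar measure and Lemma \ref{Lcount}(ii), the integral over $\Omega$ of the left side of (\ref{Emany}) is at most $\rho^{-nt-o(1)}|E|$. So $|\mathcal B_n|\le\rho^{t_0-5J\gamma-o(1)}$, which tends to $0$. By the separation of $\Gamma_D$ we have $|\Omega\setminus\mathcal D|=O(D^3\delta^{3A'})=O(\delta^3)$. On each component of $\Omega(R_0+1)$ the function $f_\rho$ has average $1$, and by Lemma \ref{Ldens}(i) it has bounded $L^2$ norm. So the measure of the part of $\mathcal G$ in each component is bounded below, and the claim follows.

Now let $g\in\mathcal R$. Since $g\in\mathcal G\setminus\mathcal B_0$, we have $f_{C_0\rho}(g)\le2f_\rho(g)$ and $f_{\rho^2/C_0}(g)\ge f_\rho(g)/2$. Let $\W_0$ be the set of $w\in\W(g,\rho)$ with $g_w\in\Omega(R_0)$. By Lemma \ref{Ldens}, for a constant $C\geq1$ independent of $\tau$,
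\[
\#\W_0\le C\rho^{1-s}f_\rho(g)\quad\text{and}\quad\sum_{w\in\W_0}f_\rho(g_w)\ge C^{-1}\rho^{1-s}f_\rho(g).
\]
Take $\tau=1/(4C^2)$. Then the terms with $f_\rho(g_w)<2\tau$ make up at most half of the sum. Each term is at most $\rho^{-\epsilon-o(1)}$, so at least $\rho^{1-s+\epsilon+o(1)}$ pairs $w\in\W_0$ satisfy $f_\rho(g_w)\ge2\tau$.

From these pairs remove the ones with $\dist(g_w,\mathcal B_n)\le\zeta$ for some $n<5J$. Since $g\notin\mathcal B_{n+1}$, there are at most $5J\rho^{-t+\gamma}$ of them. Remove also the ones with $\dist(g_w,\Gamma_D)<2\delta^{A'}$. Since $g\in\mathcal D$, Lemma \ref{Ldrift} shows that their number is at most
\[
\rho^{-t-o(1)}\big(\rho^{\kappa/2}+(\delta/\rho)^\kappa\big)\le\rho^{-t+\gamma}.
\]
As $-t+\gamma\ge1-s+3\epsilon$, at least $\rho^{1-s+2\epsilon}$ pairs remain. For each of them $B(g_w,\zeta)$ is contained in $\mathcal G\cap\mathcal D$, and is disjoint from $\mathcal B_0,\ldots,\mathcal B_{5J-1}$. By (\ref{Eempty}) it is also disjoint from $\mathcal B_{5J}$, so it is contained in $\mathcal R$. $\square$

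The last lemma will allow us to reach $\mathcal R$ from any direction. For a nonempty word $u$ let $e(u)>1$ be the leading eigenvalue of $M_u$.

\begin{lem}\label{Lirr}
Given $v\in\Lambda_2$, there is a nonempty $u\in\Lambda_1^*$ with $\log e(u)/\log e(v)\notin\mathbb Q$.
\end{lem}

\emph{Proof:} Otherwise each $e(u)$ is a unit of the real quadratic field $\mathbb Q(e(v))$, so all of them lie in one cyclic group. Let $a,b\in\Lambda_1$ be distinct, and let $c,c'$ be the diagonal entries of $M_b$ in an eigenbasis of $M_a$. Then
\[
e(a^nb)+e(a^nb)^{-1}=c\,e(a)^n+c'e(a)^{-n}.
\]
By discreteness $e(a^nb)=c\,e(a)^n$ for large $n$, and so $cc'=1=\det M_b$. Thus $M_a$ and $M_b$ share an eigenvector, and by Galois conjugation they share both. So $\varphi_a$ and $\varphi_b$ have the same fixed point in $[0,1]$, which forces $a=b$. $\square$

\subsection{Proofs of Theorem \ref{T1} and Corollaries \ref{C1} and \ref{C2}}

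\emph{Proof of Theorem \ref{T1}:} Choose concatenations $u_0,v_0$ of words from the given alphabets with $I_{u_0}\times I_{v_0}\subset O$. Replacing $F$ by $F\circ(\varphi_{u_0}\times\varphi_{v_0})$, we may assume that $[0,1]^2\subset O$. We are then free to pass to Gauss--Cantor subsets of $K_1$ and $K_2$ with nearly the same dimensions. By Section \ref{S31} we may take the alphabets to be uniform. By deleting a word from a high power of one of them, and interchanging the variables if necessary, we may assume that $d_1>d_2$. Fix $0<t_0<s-1$ and a small $\epsilon>0$. By Lemma \ref{Lthin}, we may assume that Lemma \ref{Lrec} applies. Fix a small $\rho$, with the corresponding $\zeta$ and $\mathcal R$. It suffices to find an interval of $z$ for which the slices have dimension at least $s-1-3\epsilon$.

We shall use the following observation. Let $w=(u,v)$, let $g,\tilde g$ lie in a compact set, and assume that $h=g^{-1}\tilde g$ satisfies $|h(y)-y|\le\xi q_v^{-2}$ and $|h'(y)-1|\le\xi$ at some $y\in I_v$. If $\xi$ and $q_v^{-2}$ are small, then
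\begin{equation}\label{Ejet}
\dist(g_w,\tilde g_w)=O(\xi+q_v^{-2}).
\end{equation}
Indeed, write $\varphi_v=\ell\circ k$, where $\ell$ is the affine map tangent to $\varphi_v$ at $\varphi_v^{-1}(y)$. The map $k$ lies in a fixed compact set, and the $2$-jet of $\ell^{-1}h\ell$ at $\varphi_v^{-1}(y)$ is within $O(\xi+q_v^{-2})$ of that of the identity.

Choose $g\in\mathcal R$ whose determinant has the sign of $-\partial_yF/\partial_xF$ on $[0,1]^2$. Repeated use of Lemma \ref{Lrec} gives pairs $w_n=(u_n,v_n)$, each extending the previous one, with $B(g_{w_n},\zeta)\subset\mathcal R$. The rectangles $I_{u_n}\times I_{v_n}$ shrink to a point $(x_*,y_*)\in K_1\times K_2$, and $gy_*=x_*$ by Lemma \ref{Lgeom}(i).

Take $u,v$ as in Lemma \ref{Lirr}. The level curve of $F\circ(\varphi_u^i\times\varphi_v^j)$ through $(x_*,y_*)$ has there the slope
\[
dx/dy=(c+o(1))\,e(u)^{2i}e(v)^{-2j}\quad\text{as }i,j\to\infty,
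\]
where $c\ne0$ has the sign of $g'(y_*)$. So after replacing $F$ by one of these compositions, we may assume that this slope is as close as we wish to $g'(y_*)$.

For $z$ near $z_*=F(x_*,y_*)$, write the level curve $F=z$ near $(x_*,y_*)$ as $x=\gamma_z(y)$. For a pair $w$ with $y_w$ near $y_*$, let $T_{z,w}$ be the affine map tangent to $\gamma_z$ at $y_w$, and set $H_{z,w}=(T_{z,w})_w$. By (\ref{Ejet}) applied at $y_*$, for large $n$ we have $\dist(H_{z_*,w_n},g_{w_n})<\zeta/2$. The derivative $\gamma_z'(y)$ is uniformly continuous near $(z_*,y_*)$, and $\rho$ is fixed. So (\ref{Ejet}) also shows that if $n$ is large and $z$ is near $z_*$, then
\begin{equation}\label{Eshadow}
\dist(H_{z,ww'},(H_{z,w})_{w'})<\zeta
\end{equation}
for each $w$ extending $w_n$ and each step $w'$ of scale $\rho$. Fix such an $n$, and an open interval $Z\ni z_*$ on which (\ref{Eshadow}) holds and $H_{z,w_n}\in\mathcal R$.

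Let $z\in Z$. By Lemma \ref{Lrec} and (\ref{Eshadow}), each extension $w$ of $w_n$ with $H_{z,w}\in\mathcal R$ has at least $\rho^{1-s+2\epsilon}$ one-step extensions with the same property. Keeping a fixed proportion of them, we may assume that their intervals $I_v$ have disjoint interiors. This produces a tree of pairs, and by Lemma \ref{Lgeom}(i) its branches converge to points of $(K_1\times K_2)\cap F^{-1}(z)$. At depth $k$ the intervals $I_v$ have length at least a constant times $(\rho/C)^k$. By the mass distribution principle, the second coordinates of the limit points form a set of dimension at least
\[
\frac{\log(\rho^{1-s+2\epsilon}/C)}{\log(C/\rho)},
\]
where $C$ does not depend on $\rho$. This exceeds $s-1-3\epsilon$ if $\rho$ was chosen small enough. $\square$

\emph{Proofs of Corollaries \ref{C1} and \ref{C2}:} Apply Theorem \ref{T1} to $F(x,y)=x+\lambda y$, or to $F(x,y)=xy$, on arbitrarily small neighbourhoods of each point of $K_1\times K_2\subset(0,1)^2$. This gives Corollary \ref{C1}. Corollary \ref{C2} follows since $\dim_HC(2)>\frac12$. $\square$

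\section{\label{S5}Proofs of Theorem \ref{T2} and Corollary \ref{C3}}

\emph{Proof of Theorem \ref{T2}:} The passage from sums to the spectrum follows the approach of \cite{Mo}. The function $\lambda_0$ is strictly monotone in the continued fraction formed by any right tail of the sequence. So if $\omega\in\Sigma(\Lambda)$ satisfies $\lambda_0(\omega)=m(\Lambda)$, then some right tail of $\omega$ is the expansion of $\min K(\Lambda)$ or of $\max K(\Lambda)$. Each of these two numbers is the image of one of them under some $\varphi_u$ with $u\in\Lambda$, so their expansions are eventually periodic.

Choose $a\in\Lambda^*$ which occurs only finitely often in these two expansions. By Section \ref{S31} there is a uniform alphabet $\Lambda'\subset\Lambda^*$, all of whose words begin with $a$, such that $\dim_HK(\Lambda')>\frac12$. No member of $\Sigma(\Lambda')$ attains the value $m(\Lambda)$, so we may fix $\ell$ with $m(\Lambda')<\ell<m(\Lambda)$.

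By continuity, there is a word $c\in\Lambda^*$ which contains a position $j$ with $\lambda_j>\ell$, however $c$ is extended. Let $e\in(\Lambda')^*$ be long, and consider the sequences
\[
\omega=\ldots b_{-2}b_{-1}\,ece\,b_1b_2\ldots\qquad\text{with }b_i\in\Lambda'.
\]
They are parametrized by $x=[0;b_1b_2\ldots]\in K(\Lambda')$ and $y=[0;b_{-1}^Tb_{-2}^T\ldots]\in K((\Lambda')^T)$. At positions outside $ece$ we have $\lambda_j(\omega)<\ell$. Hence $\sup_j\lambda_j(\omega)$ is attained at one of the finitely many positions inside $ece$. This supremum is at most $m(\Lambda)$. It belongs to $L$, since it equals $\limsup\lambda_j$ for a sequence in which the blocks $b_{-n}\ldots b_{-1}\,ece\,b_1\ldots b_n$, $n\ge1$, are written one after another.

For a position $j$ inside $ece$ we have $\lambda_j(\omega)=F_j(x,y)$, where $F_j$ is the sum of a M\"obius function of $x$ and a M\"obius function of $y$. The sets on which $F_j=\max_iF_i$ form a finite closed cover of $K(\Lambda')\times K((\Lambda')^T)$, so one of them has nonempty relative interior. Applying Theorem \ref{T1} there to the corresponding $F_j$, we obtain an interval contained in $L\cap(-\infty,m(\Lambda)]$. $\square$

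\emph{Proof of Corollary \ref{C3}:} We have $m(\{1,2\})=[2;\overline{1,2}]+[0;\overline{1,2}]=\sqrt{12}$, and by Markov's theorem $L\cap(-\infty,3]$ is countable. So the corollary follows from Theorem \ref{T2}. $\square$

\end{document}
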